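\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Rational curves and effective divisors on cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mirror symmetry predicts that the linear systems on a log Calabi--Yau variety are governed by its rational curves. We prove this for very general cluster varieties of any dimension, without affineness or any other positivity hypothesis. On a log Calabi--Yau compactification of such a variety, a divisor is pseudoeffective if and only if it has non-negative degree on every free rational curve. Thus free rational curves generate the whole movable cone, including its $K$-trivial face. Moreover, the dimension of the space of sections of any line bundle is the number of lattice points in a convex body cut out by holomorphic discs. Both results follow from a duality between power series, which we prove by counting the discs on which given functions of the mirror have no poles.
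\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview and context}
Gross and Siebert \cite{GS} build the mirror of a log Calabi--Yau pair $(X,D)$ out of the rational curves in $X$. When $X\setminus D$ is a cluster variety, Arg\"uz and Bousseau \cite{AB} identify this mirror with a formal degeneration of the Fock--Goncharov dual \cite{FG}. Their theorem does not require $X\setminus D$ to be affine.

One reason to construct a mirror is to learn about $X$ itself. The model is toric geometry, where the sections of a line bundle correspond to the lattice points of a polytope, with one inequality for each term of the mirror potential. The same picture is known for cluster varieties satisfying the full Fock--Goncharov conjecture \cite{GHKK,ManCox,CMMM}. That conjecture often fails \cite{GHK}. The potential may then be an infinite series, $-K_X$ need not be big, and the effective cone need not be polyhedral.

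In this paper we show that rational curves and discs still determine the effective cone and the dimension of every linear system.

\subsection{Background}
Let $N$ be a lattice of rank $n$ with dual $M$, and let $T=\operatorname{Spec}\C[M]$, with characters $x^m$. Let $e_i\in N$ and $v_i\in M$ be primitive vectors indexed by a finite set $I$. We put $b_{ij}=\langle v_i,e_j\rangle$, and assume that for some positive integers $d_i$ the matrix $B=(b_{ij})$ satisfies
\begin{equation}\label{eq:cond}
b_{ii}=0,\qquad d_ib_{ij}+d_jb_{ji}\geq 0\qquad\text{for all } i,j\in I.
\end{equation}
Every skew-symmetrizable matrix has this property.

Let $\Sigma$ be a smooth projective fan in $N_\R$ whose rays include the $\R_{\geq0}e_i$. For $t\in(\C^*)^I$, let $H_i$ be the closure of the locus $1+t_ix^{v_i}=0$ in the toric divisor of $X_\Sigma$ corresponding to $e_i$. As in \cite{AG,AB}, we assume that for general $t$ the $H_i$ are smooth, pairwise disjoint, and transverse to the toric strata.

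\begin{definition}
Let $\pi\colon X_t\to X_\Sigma$ be the blow-up of $\bigcup_iH_i$, and let $D$ be the strict transform of the toric boundary. We call $(X_t,D)$ a \emph{cluster pair}. It is \emph{very general} if $t$ lies outside a suitable countable union of proper subvarieties.
\end{definition}

If the $v_i$ are linearly independent, then $T$ acts transitively on the parameters $t$, and every cluster pair is very general. This covers the compactifications of $\mathcal X$ cluster varieties considered in \cite{AB}, and those of full rank $\mathcal A$ cluster varieties with primitive $v_i$. Dependent $v_i$ arise for the fibres of $\mathcal A_{\mathrm{prin}}$ and the symplectic fibres of $\mathcal X$. For $n=2$ and $v_i=\det(e_i,\cdot)$ one obtains all blow-ups of toric surfaces at very general points of the boundary.

A non-constant map $f\colon\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. The deformations of a free curve cover a dense subset of $X$, and a rational curve through a very general point is free \cite[II.3.10--3.11]{Kol}. The \emph{movable cone} is the closed cone spanned by the curves, of any genus, moving in dominant families. It is dual to the cone of pseudoeffective divisors \cite{BDPP}.

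\subsection{Main results}
Our first result, proved in \S\ref{sec:curves}, says that genus zero is enough.

\begin{mainthm}\label{thm:A}
Let $(X,D)$ be a very general cluster pair. An $\R$-divisor on $X$ is pseudoeffective if and only if it has non-negative degree on every free rational curve. Every integral class in the interior of the movable cone has a positive multiple represented by a free rational curve.
\end{mainthm}

For example, $-K_X$ is big if and only if its degree on free rational curves is bounded below by a positive multiple of the degree of an ample divisor. When $-K_X$ is not big, the movable cone has a non-zero face on which $K_X$ vanishes. This face contains no free curve, but each of its rays is a limit of rays spanned by free rational curves.

Theorem \ref{thm:A} is deduced from an exact formula. For a ray $\rho$ of $\Sigma$, let $u_\rho$ be its primitive generator and $D_\rho$ the corresponding component of $D$. Let $E_i$ be the exceptional divisor over $H_i$. The complement of all these divisors is $T$, so every divisor class has a representative
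\begin{equation}\label{eq:L}
L=\sum_\rho\varphi_\rho D_\rho+\sum_{i\in I}c_iE_i .
\end{equation}
In \S\ref{sec:sections} we attach to $\rho$ a power series $F_\rho=\sum_{a\in\N^I}F_{\rho,a}y^a$. Its coefficient $F_{\rho,a}$ counts, for $t$ close to $0$, holomorphic discs meeting $D_\rho$ once and $E_i$ in $a_i$ points. These discs are the small solutions of the explicit equations \eqref{eq:disc}. Writing $e(a)=\sum_ia_ie_i$, we define a compact convex set
\begin{equation}\label{eq:Delta}
\Delta(L)=\bigl\{m\in M_\R\;\big|\;\varphi_\rho+a\cdot c+\langle m,u_\rho+e(a)\rangle\geq0\ \text{ whenever } F_{\rho,a}\neq0\bigr\}.
\end{equation}

\begin{mainthm}\label{thm:B}
Let $(X,D)$ be a very general cluster pair. For every integral divisor $L$ as in \eqref{eq:L},
\[
h^0(X,L)=\#\bigl(\Delta(L)\cap M\bigr)\qquad\text{and}\qquad \vol(L)=n!\,\vol\Delta(L).
\]
\end{mainthm}

The upper bound on $h^0$ comes from the positivity of intersections of discs with divisors. The main point is to construct a section out of each lattice point. We do this in \S\ref{sec:discs} by counting discs for the transposed matrix, keeping only those on which the series $F_\rho$ define holomorphic functions. This restricted count still satisfies the wall-crossing formula, and the argument principle bounds its Newton polytope. The argument never uses that the $F_\rho$ are polynomials.

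We make no claim about special values of $t$, or about log Calabi--Yau pairs which are not cluster pairs.

\subsection{Related work}
Linear systems on anticanonical rational surfaces were determined by Harbourne \cite{Har}. In higher dimension, the cone theorems of Araujo \cite{Ara} and Lehmann \cite{Leh} describe the sum of the movable cone and the $K$-non-negative part of the Mori cone in terms of Mori fibre spaces. See \cite{Wu} for a recent form, with rational representatives of the rays. These theorems do not determine the movable cone itself.

Polytopal descriptions of sections on cluster varieties were obtained by Gross--Hacking--Keel--Kontsevich \cite{GHKK} and Mandel \cite{ManCox} under positivity hypotheses. The strongest result known to us is due to Cheung--Magee--Mandel--Muller \cite{CMMM}. It assumes that the theta functions form a basis of the ring of functions, and it rests on a reciprocity law proved when both of its sides are finite. Theorem \ref{thm:duality} below is modelled on that law, but assumes finiteness on one side only.

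The idea of obtaining theta functions from naive counts of discs is due to Keel--Yu \cite{KY}, in the affine case. Mandel \cite{ManGW} expressed the traces of cluster theta functions through counts of rational curves. The $F_\rho$ play the role of the terms of the mirror potential, but we neither use nor prove a comparison with broken lines. Equations like \eqref{eq:disc} describe the vacua of two-dimensional quiver gauge theories \cite{BPZ}, and varying the roots of one type at a time is familiar from the Bethe ansatz \cite{MV}.

\medskip
\emph{Conventions.} We work over $\C$. We write $\one_i$ for the standard basis of $\Z^I$, $a\cdot g$ for the dot product, $|a|=\sum_ia_i$, $a!=\prod_ia_i!$ and $[k]_+=\max(k,0)$. The support $\Supp F$ of a series is its set of exponents. In an analytic context, ``general'' means outside a proper analytic subset. We use the standard theory of branched analytic covers \cite{Chi}.

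\section{Counts of discs and a duality for power series}\label{sec:discs}

In this section $B$ is any integer matrix satisfying \eqref{eq:cond}. Its transpose $B^{T}$ also satisfies \eqref{eq:cond}, with weights proportional to the $1/d_i$. We fix $g\in\Z^I$, and a subspace $V\subset\C^I$ which is defined over $\Q$ and contains the columns $B\one_i$.

\subsection{Admissible series}
Let $F=\sum_aF_ay^a$ be a power series in variables $(y_i)_{i\in I}$. For $i\in I$ and $a\in\N^I$ with $a_i=0$, the \emph{$i$-string of $F$ at $a$} is $\sum_{k\geq0}F_{a+k\one_i}y_i^k$.

\begin{definition}
The series $F$ is \emph{$(B,g)$-admissible} if for every $i\in I$:
\begin{itemize}
\item[(i)] $F$ converges absolutely on a neighbourhood of the $i$-th coordinate axis;
\item[(ii)] the $i$-string of $F$ at each $a$ is a polynomial divisible by $(1+y_i)^{[-(g+Ba)_i]_+}$.
\end{itemize}
\end{definition}

As we will see in \S\ref{sec:sections}, condition (ii) expresses regularity along the exceptional divisors.

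\subsection{Discs}
Let $a\in\N^I$ and $r=|a|$. Choose a map $\iota\colon\{1,\dots,r\}\to I$ taking each value $i$ exactly $a_i$ times. We call $\iota(l)$ the \emph{type} of $l$. Let $t\in\C^I$ and $p\in\C^r$. Let $\omega$ be a $V$-valued holomorphic function near a closed disc centred at $0$, whose interior contains the $p_l$. We put
\[
y_i(z)=t_i\exp(\omega_i(z))\,z^{g_i}\prod_{l=1}^r(z-p_l)^{b_{i\iota(l)}},\qquad Q(z)=\prod_{l=1}^r(z-p_l).
\]

\begin{definition}
The triple $(t,\omega,p)$ is a \emph{disc of class $a$} if the $p_l$ are distinct and non-zero, and
\begin{equation}\label{eq:disc}
y_{\iota(l)}(p_l)=-1\qquad\text{for } 1\leq l\leq r.
\end{equation}
\end{definition}

The equations make sense because $b_{ii}=0$. They depend on $\omega$ only modulo $Q$.

Let $Y_a=\C^I\times V[z]_{\leq r}$ be the space of pairs $(t,\omega)$ with $\omega$ a polynomial of degree at most $r$. Let $Z_a\subset Y_a\times\C^r$ be the closure of the set of discs. It is a union of components of the analytic set obtained by clearing denominators in \eqref{eq:disc}. Hence all its components have dimension at least $\dim Y_a$. The following lemma is the only place where the inequality in \eqref{eq:cond} is used.

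\begin{lemma}\label{lem:small}
Let $(t,\omega,p)\in Z_a$.
\begin{itemize}
\item[(i)] If $p_l\neq0$, then $t_{\iota(l)}\neq0$.
\item[(ii)] Suppose that $t_j=0$ for all $j\neq i$. Then every non-zero $p_l$ has type $i$ and solves $t_i\exp(\omega_i(z))z^{(g+Ba)_i}=-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J=\{l\mid p_l\neq0\}$. For nearby discs, raise the $l$-th equation to the power $d_{\iota(l)}$ and multiply over $l\in J$. The result has the form
\[
U\cdot\prod_{l\in J}t_{\iota(l)}^{d_{\iota(l)}}\prod_{\substack{l,l'\in J\\ l<l'}}(p_l-p_{l'})^{d_{\iota(l)}b_{\iota(l)\iota(l')}+d_{\iota(l')}b_{\iota(l')\iota(l)}}=\pm1 .
\]
Here $U$ is a product of exponentials and of powers of $p_l$ and $p_l-p_{l'}$ with $l\in J$, $l'\notin J$. So $U$ is holomorphic at the given point. By \eqref{eq:cond} the other factors are holomorphic too. The identity therefore holds at the given point, which proves (i). Part (ii) follows from (i) by passing to the limit in \eqref{eq:disc}.
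\end{proof}

We consider the following connected subsets of $Y_a$:
\[
\Lambda_\circ=\{t=0\},\qquad \Lambda_i=\{t_i\neq0,\ t_j=0\text{ for all } j\neq i\}.
\]
The set $\Lambda_i$ is considered only when $(g+Ba)_i<0$. Let $\Lambda_*$ be one of these sets. By Lemma \ref{lem:small}, in a neighbourhood of $\Lambda_*\times\{0\}$,
\begin{equation}\label{eq:fibre}
Z_a\cap(\Lambda_*\times\C^r)\subset\Lambda_*\times\{0\}.
\end{equation}
Hence, for $\lambda\in\Lambda_*$, each branch of $Z_a$ at $(\lambda,0)$ is finite over $Y_a$. By the dimension bound, it is a branched cover of the germ $(Y_a,\lambda)$, and its general point is a disc.

\subsection{Regular discs}
Fix a finite, possibly empty, set $\cF$ of triples $(h,C,F)$, where $h\in\Z^I$, $C\in\Z$, and $F$ is a $(B^T,h)$-admissible series. For each triple we consider, on a circle $|z|=\varrho$ enclosing the $p_l$, the function
\begin{equation}\label{eq:Phi}
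\Phi(z)=z^C\prod_{l=1}^r(z-p_l)^{h_{\iota(l)}}\,F(y(z)).
\end{equation}
Given $\varrho$, a bound $R$, and a point $t^0$ of a coordinate axis, $\Phi$ is defined for all $(t,p)$ near $(t^0,0)$ and all $\omega$ with $\sup_{|z|\leq\varrho}|\omega|<R$. We say that $\Phi$ \emph{extends} if its Laurent expansion on the circle has no negative powers of $z$. The series $F(y(z))$ may well diverge inside the circle.

\begin{definition}\label{def:regular}
The triple $(t,\omega,p)$ is \emph{regular} if, for every element of $\cF$, every $\nu\in V[z]$ and all small $s\in\C$, the function $\Phi$ attached to $(t,\omega+sQ\nu,p)$ extends.
\end{definition}

We will use three properties of this notion.

\begin{itemize}
\item[(R1)] The regular points of $Y_a\times\C^r$ form an analytic subset of the domain where the functions $\Phi$ are defined. Its equations are the Taylor coefficients in $s$ of the negative Laurent coefficients.
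\item[(R2)] The germ of this subset at $(\lambda,0)$ does not depend on $\varrho$. Indeed, near $(\lambda,0)$ the function $\Phi$ is holomorphic on any given compact annulus.
\item[(R3)] In the range above, regularity depends on $\omega$ only modulo $Q$. It can be tested on any set of $\nu$ which is dense in the Banach space of continuous $V$-valued functions on $|z|\leq\varrho$ holomorphic in the interior.
\end{itemize}
To see (R3), fix $(t,p)$. The negative Laurent coefficients attached to $\omega+Q\nu$ are holomorphic functions of $\nu$ on the convex open set $\sup|\omega+Q\nu|<R$. If they vanish near $0$ on a dense set of lines through $0$, then they vanish identically.

Let $Z_a^{\mathrm{reg}}$ be the union of the branches of $Z_a$ at $(\lambda,0)$ which consist of regular points, and let $n_a^*$ be its degree over $Y_a$. Thus $n_a^*$ is the number of regular discs with $p$ near $0$, for general $(t,\omega)$ near $\lambda$. By \eqref{eq:fibre} and (R1), this number is locally constant in $\lambda\in\Lambda_*$, hence constant. The next lemma allows us to compute it with other families of functions $\omega$, which may even depend on the unknown $p$.

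\begin{lemma}\label{lem:versal}
Let $(S,\sigma_0)$ be a germ of complex manifold. Let $t(\sigma)\in\C^I$ and $\omega(z;\sigma,p)\in V$ be holomorphic near $z=0$, $\sigma=\sigma_0$, $p=0$. Assume that
\[
\sigma\longmapsto\bigl(t(\sigma),\ \omega(z;\sigma,0)\bmod z^{r+1}\bigr)\in Y_a
\]
is a submersion sending $\sigma_0$ into $\Lambda_*$. Then, for general $\sigma$ near $\sigma_0$, there are exactly $n_a^*$ points $p$ near $0$ such that $(t(\sigma),\omega(\cdot\,;\sigma,p),p)$ is a regular disc.
\end{lemma}

\begin{proof}
By Weierstrass division, the map
\[
\psi(\sigma,p)=\bigl(t(\sigma),\ \omega(z;\sigma,p)\bmod zQ\bigr)\in Y_a
\]
is holomorphic. By (R2) and (R3), we have to count the $p$ for which $(\psi(\sigma,p),p)$ is a regular disc. Consider
\[
\Psi(\sigma,s,p)=\bigl(\psi(\sigma,sp),\,p,\,s\bigr)\in Y_a\times\C^r\times\C .
\]
This is a submersion along $\{\sigma=\sigma_0,\ p=0\}$. Since $\psi(\sigma_0,sp)\in\Lambda_*$, it follows from \eqref{eq:fibre} that, after shrinking $S$, both $\Psi^{-1}(Z_a\times\C)$ and
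\[
W=\Psi^{-1}(Z_a^{\mathrm{reg}}\times\C)
\]
are branched covers of $S\times\{|s|<2\}$.

Locally $W$ is the product of $Z^{\mathrm{reg}}_a$ with a manifold on which $s$ is a coordinate. So at a general point of any slice $W_s$, the space $W$ is smooth and $ds\neq0$. As $W_s\to S$ is generically unramified, the cover $W$ is unramified over a general point of $S\times\{s\}$. Hence the degree of $W_s\to S$ is independent of $s$. For $s=0$ it equals $n_a^*$.

Finally, the points of $Z_a$ which are not discs, and the regular points on branches not in $Z^{\mathrm{reg}}_a$, form a subset of codimension greater than $r$ in $Y_a\times\C^r$. Its preimage in the slice $s=1$ has dimension less than $\dim S$. The required number is therefore the degree of $W_1\to S$.
\end{proof}

\subsection{Wall-crossing}
Permutations of the points of the same type act freely on regular discs. So the \emph{disc series}
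\begin{equation}\label{eq:G}
G=\sum_{a\in\N^I}G_ay^a,\qquad G_a=n_a^\circ/a!,
\end{equation}
attached to $(B,g,V,\cF)$ has non-negative integer coefficients.

\begin{lemma}\label{lem:wall}
Suppose that $(g+Ba)_i=-k<0$. Then
\[
\frac{n_a^\circ}{a!}=\sum_{j=0}^{\min(k,a_i)}\binom kj\,\frac{n^i_{a-j\one_i}}{(a-j\one_i)!}.
\]
\end{lemma}

\begin{proof}
As $b_{ii}=0$, the integer $(g+Ba)_i$ does not depend on $a_i$, so the right-hand side is defined.

By Lemma \ref{lem:small}, over a small polydisc $Y^0$ around $0\in Y_a$, the part of $Z_a$ where all $|p_l|<1/2$ is a branched cover. We test regularity there on the unit circle. Over a general point of $Y^0$ there are $n_a^\circ$ regular discs. We count them for $\sigma=(t,\omega)$ near a point $\sigma_0\in Y^0$ with $\omega=0$, $t_i\neq0$ small, and $t_j=0$ for $j\neq i$.

By Lemma \ref{lem:small}, each $p_l$ is then close either to $0$ or to one of the $k$ roots of $z^k=-t_i$, and the second case occurs only in type $i$. Fix the set $J$ of indices in the second case, together with the root assigned to each of them. Let $p'=(p_l)_{l\notin J}$.

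\emph{Step 1: the equations.} The function $y_i$ does not involve the points of type $i$, and the roots of $z^k=-t_i$ are simple. So for $l\in J$ the equation \eqref{eq:disc} has a unique solution $p_l=q_l(t_i,\omega_i,p')$, which is holomorphic in its arguments. Since the $p_l$ must be distinct, the assigned roots must be distinct. The other equations say that $(t,\omega',p')$ is a disc of class $a-|J|\one_i$, where
\[
\omega'(z)=\omega(z)+\sum_{l\in J}\log(z-q_l)\,B\one_i
\]
on a small disc $|z|\leq\varrho$ not containing the $q_l$.

This family satisfies the hypothesis of Lemma \ref{lem:versal} for $\Lambda_i$. Indeed, at $p'=0$, the Taylor polynomial of $\omega'$ of degree $r$ has the form $\omega+\chi(t_i,\omega_i)B\one_i$, where $\chi$ is a scalar polynomial in $z$. The $i$-th entry of $B\one_i$ is zero, so this change of variables is invertible. Truncating to lower degree is a submersion.

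\emph{Step 2: regularity.} We claim that $(t,\omega,p)$ is regular if and only if $(t,\omega',p')$ is regular. Write $Q=\Pi Q'$ with $\Pi=\prod_{l\in J}(z-q_l)$, and add $sQ\nu$ to both $\omega$ and $\omega'$. This preserves the equalities $y_i(q_l)=-1$. For $(h,C,F)\in\cF$, the functions \eqref{eq:Phi} attached to the two triples are related by $\Phi=\Pi^{h_i}\Phi'$.

Expand $F$ as the sum, over $\alpha\in\N^I$ with $\alpha_i=0$, of $y^\alpha$ times its $i$-string at $\alpha$. The function $\Pi^{h_i}y(z)^\alpha$ has order $(h+B^T\alpha)_i$ at each $q_l$. By admissibility, the string vanishes there to order at least $[-(h+B^T\alpha)_i]_+$. So every term of the resulting series for $\Phi$ is holomorphic on the annulus $\varrho\leq|z|\leq1$. For $\sigma$ near $\sigma_0$ the series converges uniformly on both boundary circles. By the maximum principle it converges on the annulus.

Consequently $\Phi$ extends from the unit circle if and only if it extends from the circle $|z|=\varrho$. As $\Pi$ is invertible on $|z|\leq\varrho$, this holds if and only if $\Phi'$ extends. The functions $\Pi\nu$ with $\nu\in V[z]$ are dense on the small disc, so the claim follows from (R3).

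\emph{Step 3: the count.} By Lemma \ref{lem:versal}, each choice of $J$ with $|J|=j$ and of distinct assigned roots contributes $n^i_{a-j\one_i}$ regular discs. There are $\binom{a_i}{j}\binom kj\,j!$ such choices. Dividing by $a!$ gives the formula.
\end{proof}

\begin{theorem}\label{thm:admissible}
The disc series $G$ is $(B,g)$-admissible.
\end{theorem}

\begin{proof}
Suppose that $G_a\neq0$, and take a disc of class $a$ with $(t,\omega,p)$ close to $0$. Write $y_i=t_i\exp(\omega_i)P_1/P_2$ with $P_1,P_2$ coprime monic polynomials. The $a_i$ points of type $i$ are zeros of $P_2+t_i\exp(\omega_i)P_1$ in the unit disc. Rouch\'e's theorem gives
\begin{equation}\label{eq:linear}
a_i\leq\deg P_2=[-g_i]_++\sum_{j\neq i}[-b_{ij}]_+a_j .
\end{equation}
In particular all strings of $G$ are polynomials. If $(g+Ba)_i=-k<0$, Lemma \ref{lem:wall} writes the $i$-string at $a$ as $(1+y_i)^k$ times a series with non-negative coefficients. That series is then a polynomial as well, which proves (ii).

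For (i), choose a basis $(\beta_\mu)$ of $V$ consisting of integer vectors. Apply Lemma \ref{lem:versal} to $\omega=\sum_\mu\log(w_\mu)\beta_\mu$, where the $w_\mu$ are polynomials of degree at most $r$ close to $1$. We find that $n_a^\circ$ is at most the number of isolated solutions of $r$ polynomial equations in $p$ of degree at most $\gamma r$, with $\gamma$ independent of $a$. B\'ezout's theorem gives $n_a^\circ\leq(\gamma r)^r$. Since $r^r\leq3^rr!\leq(3|I|)^ra!$, we obtain $G_a\leq(3\gamma|I|)^{|a|}$. Together with \eqref{eq:linear}, this proves convergence near each axis.
\end{proof}

\subsection{The duality theorem}

\begin{theorem}\label{thm:duality}
Let $\cF$ be a finite set of triples $(h,C,F)$, where $F$ is $(B^T,h)$-admissible, $F(0)\neq0$, and
\[
C+a\cdot g\geq0\qquad\text{for all } a\in\Supp F .
\]
Then there is a $(B,g)$-admissible series $G$ with non-negative integer coefficients and $G(0)=1$ such that, for every $(h,C,F)\in\cF$,
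\[
C+a\cdot h\geq0\qquad\text{for all } a\in\Supp G .
\]
\end{theorem}

\begin{proof}
Let $G$ be the disc series attached to $(B,g,\C^I,\cF)$. It is admissible by Theorem \ref{thm:admissible}.

For the class $0$ there are no points $p_l$ and no equations. The term of $\Phi$ indexed by $a\in\Supp F$ is $z^{C+a\cdot g}$ times a holomorphic function, so $\Phi$ extends. Hence $G(0)=1$.

If $G_a\neq0$, there are regular discs of class $a$ with $(t,\omega,p)$ arbitrarily close to $0$. On the unit circle, $\Phi$ is then close to $F(0)z^{C+a\cdot h}$. Since $\Phi$ extends holomorphically to the unit disc, its winding number $C+a\cdot h$ is non-negative.
\end{proof}

\section{Sections of line bundles on cluster pairs}\label{sec:sections}

We return to a cluster pair, with $b_{ij}=\langle v_i,e_j\rangle$. In this section we define the series $F_\rho$ and prove Theorem \ref{thm:B}.

\subsection{The series attached to the boundary}
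Define $h\colon N_\C\to\C^I$ by $h(u)=(\langle v_i,u\rangle)_{i\in I}$, and let $V$ be its image. It contains the columns $B\one_j=h(e_j)$.

\begin{definition}
For a ray $\rho$ of $\Sigma$, let $F_\rho$ be the disc series \eqref{eq:G} attached to $(B,h(u_\rho),V,\emptyset)$.
\end{definition}

By Theorem \ref{thm:admissible}, $F_\rho$ is $(B,h(u_\rho))$-admissible, and $F_\rho(0)=1$. To see what it counts, take a disc $(t,\omega,p)$, write $\omega=h(\xi)$ with $\xi$ holomorphic and $N_\C$-valued, and put
\begin{equation}\label{eq:x}
x(z)=\exp(\xi(z))\,z^{u_\rho}\prod_l(z-p_l)^{e_{\iota(l)}}\in T .
\end{equation}
Then $y_i(z)=t_ix(z)^{v_i}$. At $z=p_l$, the map $x$ meets the toric divisor of $e_{\iota(l)}$ transversally, and \eqref{eq:disc} says that it does so at a point of $H_{\iota(l)}$. At this point its lift to $X_t$ meets $E_{\iota(l)}$ transversally and misses $D$.

For an $\R$-divisor $L$ as in \eqref{eq:L}, we define $\Delta(L)$ by \eqref{eq:Delta}. It is a closed convex subset of the polytope
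\[
P(L)=\{m\in M_\R\mid\varphi_\rho+\langle m,u_\rho\rangle\geq0\text{ for all }\rho\},
\]
and $\Delta(kL)=k\Delta(L)$ for $k>0$.

\begin{example}
Let $X$ be the blow-up of $\PP^2$ at a point, with $u_1=e=(1,0)$, $u_2=(0,1)$, $u_3=(-1,-1)$ and $v=(0,1)$. Then $F_1=F_2=1$ and $F_3=1+y$. For $L=dD_3-kE$ with $0\leq k\leq d$, the set $\Delta(L)$ is the part of the triangle $P(L)$ where $m_2\leq d-k$. It has $\binom{d+2}2-\binom{k+1}2$ lattice points, as expected.
\end{example}

\subsection{Sections as Laurent polynomials}
Let $L$ be integral. For $f\in\C[M]$, let $f_{i,k}$ be the sum of the terms of $f$ whose exponents pair to $k$ with $e_i$. The order of $f$ along $E_i$ is the minimum over $k$ of $k$ plus the multiplicity of $1+t_ix^{v_i}$ as a factor of $f_{i,k}$. Hence $H^0(X_t,L)$ is the space $\Gamma_t$ of Laurent polynomials $f$ with exponents in $P(L)$ such that
\begin{equation}\label{eq:div}
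(1+t_ix^{v_i})^{[-k-c_i]_+}\ \text{ divides }\ f_{i,k}\qquad\text{for all } i,k .
\end{equation}
These are linear conditions depending algebraically on $t\in(\C^*)^I$. Let $\mathcal T_L$ be the dense Zariski open set where $\dim\Gamma_t$ is minimal. On $\mathcal T_L$ the subspace $\Gamma_t$ varies continuously.

\begin{lemma}\label{lem:upper}
For $t\in\mathcal T_L$, we have $\dim\Gamma_t\leq\#(\Delta(L)\cap M)$.
\end{lemma}

\begin{proof}
Choose a sequence $t^{(k)}\to0$ in $\mathcal T_L$ such that $\Gamma_{t^{(k)}}$ converges in the Grassmannian to a subspace $\Gamma_0$. It suffices to show that every $f\in\Gamma_0$ has its exponents in $\Delta(L)$.

Fix $\rho$, $a\in\Supp F_\rho$ and a constant $\xi\in N_\C$. The germ of $Z_a$ at $t=0$, $\omega=h(\xi)$, $p=0$ is a non-empty branched cover, and its general fibre consists of discs. So, after perturbing the $t^{(k)}$ without changing $\Gamma_0$, we can find discs
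\[
(t^{(k)},h(\xi^{(k)}),p^{(k)})\qquad\text{with }\xi^{(k)}\to\xi\text{ and } p^{(k)}\to0 .
\]
Let $x^{(k)}$ be the corresponding maps \eqref{eq:x}, and choose $f^{(k)}\in\Gamma_{t^{(k)}}$ converging to $f$. The functions
\[
z^{\varphi_\rho}\prod_l(z-p^{(k)}_l)^{c_{\iota(l)}}\;f^{(k)}(x^{(k)}(z))
\]
are holomorphic on the unit disc. At $0$ this holds because the exponents of $f^{(k)}$ lie in $P(L)$, and at the $p_l^{(k)}$ it follows from \eqref{eq:disc} and \eqref{eq:div}. On the unit circle they converge to
\[
z^{\varphi_\rho+a\cdot c}\,f\bigl(\exp(\xi)z^{u_\rho+e(a)}\bigr).
\]
This Laurent polynomial in $z$ therefore has no negative powers, for any $\xi$. Hence every exponent $m$ of $f$ satisfies $\varphi_\rho+a\cdot c+\langle m,u_\rho+e(a)\rangle\geq0$.
\end{proof}

\begin{lemma}\label{lem:lower}
For each $m\in\Delta(L)\cap M$ and all small $t\in(\C^*)^I$, there is an element $f_{m,t}\in\Gamma_t$, such that $f_{m,t}\to x^m$ as $t\to0$.
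\end{lemma}

\begin{proof}
Put $g_i=c_i+\langle m,e_i\rangle$ and $C_\rho=\varphi_\rho+\langle m,u_\rho\rangle$. The condition $m\in\Delta(L)$ says that $C_\rho+a\cdot g\geq0$ for all $\rho$ and all $a\in\Supp F_\rho$. Apply Theorem \ref{thm:duality} to the matrix $B^T$ and the triples $(h(u_\rho),C_\rho,F_\rho)$. We obtain a $(B^T,g)$-admissible series $G$ with $G(0)=1$. With $v(a)=\sum_ja_jv_j$, define
\[
f_{m,t}=\sum_aG_a\,t^a\,x^{m+v(a)} .
\]
For $a\in\Supp G$ we have
\[
\varphi_\rho+\langle m+v(a),u_\rho\rangle=C_\rho+a\cdot h(u_\rho)\geq0 .
\]
So all exponents lie in the finite set $P(L)\cap M$. The coefficients converge for small $t$, and $f_{m,t}\to x^m$.

Finally, $c_i+\langle m+v(a),e_i\rangle=(g+B^Ta)_i$. By admissibility, the contribution of each $i$-string of $G$ satisfies the conditions \eqref{eq:div} for this $i$. These conditions define a closed subspace of a finite-dimensional vector space, so the sum satisfies them too.
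\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For small $t$ the $f_{m,t}$ are linearly independent. Since $\mathcal T_L$ contains arbitrarily small $t$, Lemmas \ref{lem:upper} and \ref{lem:lower} give $\dim\Gamma_t=\#(\Delta(L)\cap M)$ on all of $\mathcal T_L$. A very general $t$ lies in $\mathcal T_L$ for every $L$. The formula for the volume follows by counting the lattice points of $\Delta(kL)=k\Delta(L)$ as $k\to\infty$.
\end{proof}

\section{Free rational curves and the pseudoeffective cone}\label{sec:curves}

In this section we glue discs into rational curves, and deduce Theorem \ref{thm:A} by linear programming duality.

\subsection{Gluing discs}
For $L$ as in \eqref{eq:L}, let $\|L\|$ be the largest absolute value of its coefficients. The point of the next lemma is that the error term does not depend on the number of discs.

\begin{lemma}\label{lem:glue}
There is a constant $\gamma$, depending only on $\Sigma$, with the following property. Let $\rho_1,\dots,\rho_s$ be rays, with $s\geq1$, and let $a^j\in\Supp F_{\rho_j}$ satisfy
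\[
|a^j|\leq r,\qquad\sum_{j=1}^s\bigl(u_{\rho_j}+e(a^j)\bigr)=0 .
\]
Then, for $t$ in a dense Zariski open set, through a general point of $X_t$ there passes a rational curve $f\colon\PP^1\to X_t$ such that, for every $L$,
\[
\Bigl|\deg f^*L-\sum_{j=1}^s(\varphi_{\rho_j}+a^j\cdot c)\Bigr|\leq\gamma\, r\,\|L\| .
\]
\end{lemma}

\begin{proof}
Fix distinct points $q_1,\dots,q_s\in\C^*$, and identify $T$ with $(\C^*)^n$. Let $w=(w_1,\dots,w_n)$ be polynomials in $1/z$ of degree at most $r$, close to $1$. Put $r_j=|a^j|$, and let $\iota_j$ be the type function of $a^j$. For small $p=(p^1,\dots,p^s)$ with $p^j\in\C^{r_j}$, consider the rational map
\[
x(z)=w(z)\prod_{j=1}^s\Bigl((z-q_j)^{u_{\rho_j}}\prod_{l=1}^{r_j}(z-q_j-p^j_l)^{e_{\iota_j(l)}}\Bigr).
\]
By the balancing condition, $x(\infty)=w(\infty)\in T$.

\emph{Step 1: solving the equations.} In the coordinate centred at $q_j$, the map $x$ has the form \eqref{eq:x}, with a function $\xi_j$ depending holomorphically on $(w,p)$. Let $\omega^j(w,p)\in V[z]_{\leq r_j}$ be the remainder of $h(\xi_j)$ modulo $z\prod_l(z-p^j_l)$. The $r$-jet of $w$ at $q_j$ can be varied freely, so $w\mapsto\omega^j(w,0)$ is a submersion. Therefore the condition
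\[
(t,\omega^j(w,p),p^j)\in Z_{a^j}
\]
defines a germ of pure codimension $r_j$ at the point $t=0$, $w=1$, $p=0$. Here $Z_{a^j}$ is formed with $g=h(u_{\rho_j})$, and the germ is non-empty because $a^j\in\Supp F_{\rho_j}$.

The intersection $Z$ of these $s$ germs has codimension at most $\sum_jr_j$. By Lemma \ref{lem:small}, $t=0$ implies $p=0$ on $Z$. Hence $Z$ is finite over the space of pairs $(t,w)$, and maps onto a neighbourhood of $(0,1)$.

\emph{Step 2: avoiding degenerate solutions.} Call a point of $Z_{a^j}$ \emph{good} if it is a disc and $y_i(0)\neq-1$ for all $i$ with $e_i=u_{\rho_j}$. The other points form an analytic subset, which contains no branch of $Z_{a^j}$. Indeed, adding $Q\nu$ to $\omega$, with $\nu\in V$ constant, preserves discs and multiplies $y_i(0)$ by $\exp(Q(0)\nu_i)$, and we can take $\nu_i\neq0$. So there is a non-zero holomorphic germ $\delta_j(t,\omega)$ such that all points over $\{\delta_j\neq0\}$ are good. Let $\delta_j^0$ be its non-zero homogeneous part of lowest degree $k_j$ in $t$.

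Choose a small closed ball of pairs $(\bar t,w)$ on which none of the functions $\delta^0_j(\bar t,\omega^j(w,0))$ vanishes. This is possible since each $\omega^j(\cdot,0)$ is a submersion. As $\epsilon\to0$, the points of $Z$ over $(\epsilon\bar t,w)$ have $p\to0$ uniformly, so that
\[
\epsilon^{-k_j}\,\delta_j(\epsilon\bar t,\omega^j(w,p))\longrightarrow\delta_j^0(\bar t,\omega^j(w,0))\neq0 .
\]
Thus, for $(t,w)$ in a non-empty open set, there is a solution $p$ which is good at every $q_j$.

\emph{Step 3: the curve.} Consider the triples $(t,w,p)$ with the following properties:
\begin{itemize}
\item the points $q_j$ and $q_j+p^j_l$ are distinct, and $w$ takes values in $T$ at these points and at $\infty$;
\item $t_ix^{v_i}=-1$ at each point $q_j+p^j_l$ of type $i$;
\item $t_ix^{v_i}\neq-1$ at $q_j$ whenever $e_i=u_{\rho_j}$.
\end{itemize}
They form an algebraic variety. By Step 2, its image under $(t,w,p)\mapsto(t,w(\infty))$ has non-empty interior, so it contains a dense Zariski open set.

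For such a triple, let $f\colon\PP^1\to X_t$ extend $x$. The point $q_j$ contributes $\varphi_{\rho_j}$ to $\deg f^*L$, and the points $q_j+p^j_l$ contribute $a^j\cdot c$. All other contributions come from the zeros and poles of the coordinates of $w$, whose total multiplicity is at most $2nr$. Their intersection number with the toric boundary is thus at most $\gamma r$, for some $\gamma$ depending only on $\Sigma$. The pull-back of the toric boundary to $X_t$ is $\sum_\rho D_\rho+\sum_iE_i$, and the estimate follows.
\end{proof}

\subsection{The pseudoeffective cone}

\begin{theorem}\label{thm:cone}
Let $(X,D)$ be a very general cluster pair and let $L$ be an $\R$-divisor as in \eqref{eq:L}. The following are equivalent:
\begin{itemize}
\item[(i)] $L$ is pseudoeffective;
\item[(ii)] $L$ has non-negative degree on every free rational curve;
\item[(iii)] $\Delta(L)$ is non-empty.
\end{itemize}
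\end{theorem}

\begin{proof}
Free curves move in dominant families, so (i) implies (ii).

Assume (iii) and let $m\in\Delta(L)$. Choose a rational point $m'$ close to $m$. Choose rational numbers $\varphi'_\rho$ and $c'_i$, close to $\varphi_\rho$ and $c_i$, such that
\[
\varphi'_\rho+\langle m',u_\rho\rangle\geq\varphi_\rho+\langle m,u_\rho\rangle,\qquad c_i'+\langle m',e_i\rangle\geq c_i+\langle m,e_i\rangle .
\]
They define a $\Q$-divisor $L'$ with $m'\in\Delta(L')$, because the exponents $a$ in \eqref{eq:Delta} are non-negative. By Theorem \ref{thm:B}, a multiple of $L'$ has a non-zero section. Letting $L'$ tend to $L$ proves (i).

Finally, assume that $\Delta(L)$ is empty. Since $P(L)$ is compact, finitely many of the inequalities in \eqref{eq:Delta} already have no common solution. Their linear parts are integral. By Farkas' lemma there is thus a finite list of pairs $(\rho_j,a^j)$, with repetitions and with $a^j\in\Supp F_{\rho_j}$, such that
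\[
\sum_j\bigl(u_{\rho_j}+e(a^j)\bigr)=0,\qquad\ell:=\sum_j(\varphi_{\rho_j}+a^j\cdot c)<0 .
\]
Let $r=\max_j|a^j|$, and apply Lemma \ref{lem:glue} to $k$ copies of this list. There are only countably many lists, so the lemma applies to our very general $t$. We obtain a rational curve through a very general point of $X$, hence a free one, on which $L$ has degree at most $k\ell+\gamma r\|L\|$. This is negative for large $k$, so (ii) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The first assertion is contained in Theorem \ref{thm:cone}. By \cite{BDPP}, it says that the classes of free rational curves span a convex cone whose closure is the movable cone. An integral class in the interior therefore has a positive multiple which is a sum of such classes. Two free curves can be deformed to pass through a common point, and their union then deforms to a free rational curve \cite[II.7.6]{Kol}. Hence this sum is itself the class of a free rational curve.
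\end{proof}

\end{document}
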